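\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Nm{\mathsf N}
\newcommand{\defeq}{\mathrel{:=}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}

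\begin{document}
\title{Nonarchimedean determinants and Whitehead groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every discrete group \(G\), the map from the colimit of the Whitehead groups of its finite subgroups to \(\Wh(G)\) is rationally injective. This was conjectured as a consequence of the Farrell--Jones conjecture, and was proved by L\"uck, Reich, Rognes and Varisco under finiteness hypotheses on the homology of centralisers. Our proof extends the Oliver--Taylor logarithm to infinite groups by integrating a trace along overconvergent \(p\)-adic homotopies. We also show, again for every group, that the Farrell--Jones assembly map is rationally injective in degree one over fields of characteristic zero, and in negative degrees over \(\Z\).
\end{abstract}

\maketitle

\section{Introduction}

In what follows, \(G\) is an arbitrary discrete group, and a subscript \(\Q\) means tensoring with \(\Q\). Given a prime \(p\), we fix a primitive \(p\)-th root of unity \(\zeta\) and put \(V=\Z_p[\zeta]\), \(\pi=\zeta-1\) and \(F=V[1/p]\).

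The Whitehead group \(\Wh(G)=K_1(\Z G)/{\pm G}\) classifies the \(h\)-cobordisms on a closed manifold of dimension at least five with fundamental group \(G\). For finite groups, Bass computed its rank from Dirichlet's unit theorem (\cite{Bass66}). For infinite groups, the expected answer is given by the Farrell--Jones conjecture (\cite{FJ}). It predicts in particular that conjugation accounts for all rational relations between the classes that come from finite subgroups. That is, the map
\begin{equation}\label{eq:main}
\colim_{H\subseteq G\text{ finite}}\Wh(H)_\Q\longrightarrow \Wh(G)_\Q
\end{equation}
should be injective for every \(G\). This statement is singled out as a conjecture in the survey of Reich and Varisco (\cite{RV}).

Outside the class of groups for which the Farrell--Jones conjecture is known, two methods have been applied to \eqref{eq:main}. L\"uck and R\o rdam treated the contribution of a finite \emph{normal} subgroup, using determinants in von Neumann algebras (\cite{LRo}). The strongest general result that we know of is due to L\"uck, Reich, Rognes and Varisco, and rests on the cyclotomic trace of B\"okstedt, Hsiang and Madsen (\cite{BHM}). It says that \eqref{eq:main} is injective if \(H_1(Z_GC;\Z)\) and \(H_2(Z_GC;\Z)\) are finitely generated for the centraliser \(Z_GC\) of every finite cyclic subgroup \(C\) (\cite[Theorem 1.1]{LRRV}). We remove these hypotheses.

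\begin{theorem*}
The map \eqref{eq:main} is injective for every group \(G\).
\end{theorem*}

The idea comes from Mukherjee's nonarchimedean bivariant \(K\)-theory (\cite{Muk}), in which homotopies are overconvergent power series. Building on work of Calvo, Hamida and Tamme, he shows that the resulting \(K\)-theory of a Banach \(V\)-algebra sees only the reduction mod \(\pi\), and yet has a Chern character in characteristic zero. So an automorphism congruent to the identity mod \(\pi\) fixes the image of the Chern character. If it multiplies a trace by \(\zeta\), that trace can have no periods, and its determinant is single-valued. Group algebras need not have such automorphisms, but the crossed products of their \(p\)-th tensor powers by \(\Z/p\) always do. We need the principle only for paths of invertible elements, where we prove it directly.

We now go through the sections in turn.

Section \ref{sec:background} reduces questions about finite subgroups to cyclic ones, and recalls the assembly map and earlier constructions of \(p\)-adic logarithms. Section \ref{sec:homotopies} defines the determinant of a dagger homotopy and proves the vanishing of periods just described.

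Section \ref{sec:logarithm} constructs a homomorphism \(\Gamma\) on \(K_1\) of the \(p\)-adically completed group algebra of \(G\). On matrices congruent to \(1\) mod \(p\) it is given by the formula of Oliver and Taylor,
\[
\Gamma(u)=\Bigl(1-\frac{\Phi}{p}\Bigr)\tr\log u,
\]
where \(\Phi\) raises conjugacy classes to the \(p\)-th power. The main theorem is deduced in Section \ref{sec:whitehead}, together with an explicit lower bound for the rank of \(\Wh(G)\).

Section \ref{sec:assembly} concerns the full assembly map. We show that
\[
H_n^G(\underline EG;\mathbf K_R)_\Q\longrightarrow K_n(RG)_\Q
\]
is injective for every \(G\) in two cases: when \(n=1\) and \(R\) is a field of characteristic zero, and when \(n<0\) and \(R=\Z\).

\section{Background}\label{sec:background}

\subsection{Preliminaries from induction theory}

Colimits over \(H\) are taken over the category whose objects are the finite subgroups of \(G\), and whose morphisms are the homomorphisms given by conjugation in \(G\). For a finite cyclic subgroup \(C\), we view \(W_GC\defeq N_GC/Z_GC\) as a subgroup of \(\Aut(C)\). The set of conjugacy classes of \(G\) is denoted by \(G_\natural\). For a commutative ring \(R\), we write \(a\mapsto[a]\) for the projection \(RG\to R[G_\natural]\).

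\begin{definition}
For a finite cyclic group \(C\), an element of \(K_n(RC)_\Q\) is \emph{primitive} if its restriction to every proper subgroup vanishes. A \emph{reduced family} consists of finitely many pairwise nonconjugate finite cyclic subgroups \(C_i\subseteq G\), together with primitive, \(W_GC_i\)-invariant elements \(x_i\in K_n(RC_i)_\Q\).
\end{definition}

The next lemma is standard (compare \cite{Lu}).

\begin{lemma}\label{lem:reduced}
Every element of \(\colim_H K_n(RH)_\Q\) is the sum of a reduced family.
\end{lemma}

\begin{proof}
By the induction theorem of Artin and Swan, \(K_n(RH)_\Q\) is spanned by classes induced from cyclic subgroups (see \cite{BL}). Let \(C\) be cyclic. The operators \(e_{C'}\defeq[C:C']^{-1}\ind_{C'}^C\res_{C'}^C\) for \(C'\subseteq C\) commute, and \(\res_{C'}^C\circ(1-e_{C'})=0\), by the double coset formula. Put \(\theta_C\defeq\prod_{C'\ne C}(1-e_{C'})\). For any \(x\), the class \(\theta_Cx\) is primitive, and \(x-\theta_Cx\) is a sum of classes induced from proper subgroups. By induction on the order, the colimit is spanned by primitive classes. Finally, we collect the terms that belong to conjugate subgroups and average over the finite groups \(W_GC\). Neither step changes the element of the colimit.
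\end{proof}

Let \(k\) be a field of characteristic zero. For \(C'\subseteq C\) as above, the trace of the free \(kC'\)-algebra \(kC\) is \(\ell\mapsto[C:C']\,\ell|_{C'}\). We call \(\ell\in kC\) \emph{primitive} if these traces vanish for all \(C'\neq C\). Equivalently, \(\ell\) is supported on the generators of \(C\).

\begin{lemma}\label{lem:detect}
Let \(C_i\subseteq G\) be finitely many pairwise nonconjugate finite cyclic subgroups, and let \(\ell_i\in kC_i\) be primitive and \(W_GC_i\)-invariant. If \(g\) generates \(C_j\), the coefficient of \([g]\) in \(\sum_i[\ell_i]\) is \(|W_GC_j|\,\ell_j(g)\).
\end{lemma}

\begin{proof}
No generator of \(C_i\) is conjugate to \(g\) for \(i\ne j\). The generators of \(C_j\) that are conjugate to \(g\) form a single free \(W_GC_j\)-orbit.
\end{proof}

The following facts about the assembly map for the family of finite subgroups are used only in Section \ref{sec:assembly}. L\"uck's equivariant Chern character (\cite{Lu}) is an isomorphism
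\begin{equation}\label{eq:chern}
H_n^G(\underline EG;\mathbf K_R)_\Q\cong\bigoplus_{(C)}\ \bigoplus_{a+b=n}H_a(Z_GC;\Q)\otimes_{\Q W_GC}\theta_CK_b(RC)_\Q,
\end{equation}
where \((C)\) runs through the conjugacy classes of finite cyclic subgroups. The summands with \(a=0\) make up \(\colim_HK_n(RH)_\Q\), and the assembly map restricts to induction on them. For \(R=k\), the same decomposition holds for Hochschild homology over \(k\). The Dennis trace is compatible with the two decompositions and with the assembly maps, and the assembly map in Hochschild homology is injective for every group (\cite[Section 1]{LR}).

\subsection{Logarithms and determinants for group algebras}

For finite \(G\), Oliver and Taylor independently introduced the logarithm \((1-\Phi/p)\circ\log\) on \(K_1(\Z_pG)\) (see \cite[Chapter 6]{Ol} and \cite{Tay}). It can be defined by the usual series because every invertible matrix has a power congruent to \(1\) mod \(p\). This fails for infinite groups. Deninger constructed a \(p\)-adic Fuglede--Kadison determinant for residually finite groups for which \(K_1(\mathbb F_pG)\) is torsion modulo the classes of group elements (\cite{Den}).

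For complex Banach algebras, de la Harpe and Skandalis define a determinant by integrating a trace along paths of invertible elements (\cite{HS}). Its indeterminacy consists of the integrals over loops, which we call \emph{periods}. The \(p\)-adic counterpart is the degree one part of Karoubi's relative Chern character, as studied by Hamida and Tamme (see \cite{Tam}).

\section{Analytic homotopies and determinants}\label{sec:homotopies}

\subsection{Dagger paths}

By a Banach \(V\)-algebra we mean a unital, torsionfree, \(\pi\)-adically complete \(V\)-algebra \(B\). A \emph{trace} on \(B\) is a bounded \(V\)-linear map \(T\colon B\to E\) into a Banach \(F\)-vector space with \(T(ab)=T(ba)\). We extend it to \(B[1/p]\), and coefficientwise to power series.

Let \(B\langle t\rangle\) be the \(\pi\)-adic completion of \(B[t]\). Let \(B\langle t\rangle^\dagger\) consist of the series \(\sum b_jt^j\) for which there is an \(m\ge1\) with \(b_j\in\pi^{\lfloor j/m\rfloor}B\) for all \(j\). This is the algebra of dagger homotopies used in \cite{Muk}. It is a subring of \(B\langle t\rangle\), and it is stable under differentiation. Since the valuation of \(j+1\) is \(O(\log j)\), the integral
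\[
\int_0^1\sum_j b_jt^j\,dt\defeq\sum_j\frac{b_j}{j+1}
\]
of such a series converges in \(B[1/p]\).

\begin{definition}
A \emph{dagger path} is a unit \(\gamma\) of \(B\langle t\rangle^\dagger\). Its \emph{determinant} is
\[
\Det_T(\gamma)\defeq\int_0^1T(\gamma'\gamma^{-1})\,dt\in E.
\]
\end{definition}

The Leibniz rule and the trace property give \(\Det_T(\gamma\eta)=\Det_T(\gamma)+\Det_T(\eta)\).

\begin{example}\label{ex:linear}
Suppose that \(x\in B\) satisfies \(x^m\in\pi B\) for some \(m\geq 1\). Then \(1+tx\) is a dagger path with inverse \(\sum_j(-x)^jt^j\). Termwise integration gives \(\Det_T(1+tx)=T\log(1+x)\).
\end{example}

\begin{lemma}\label{lem:congruence}
If a dagger path \(\gamma\) is congruent to \(1\) modulo \(\pi B\langle t\rangle\), then
\[
\Det_T(\gamma)=T\log\gamma(1)-T\log\gamma(0).
\]
The map \(T\log\colon1+\pi B\to E\) is a homomorphism, and it is invariant under conjugation by \(B^\times\).
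\end{lemma}

\begin{proof}
Write \(\gamma=1+x\). The series \(\log\gamma=\sum_{j\geq1}(-1)^{j-1}x^j/j\) converges in \(B\langle t\rangle[1/p]\), where differentiation and evaluation at \(0\) and \(1\) are continuous. From \(T((x^j)')=jT(x'x^{j-1})\) we get \((T\log\gamma)'=T(\gamma'\gamma^{-1})\). So if \(T\log\gamma=\sum c_jt^j\), then \(\Det_T(\gamma)=\sum_{j\ge1}c_j\), which is the first claim.

For \(x,y\in\pi B\), apply this to \((1+tx)(1+ty)\). With Example \ref{ex:linear}, it shows that \(T\log\) is a homomorphism. Conjugation invariance follows from the trace property.
\end{proof}

\subsection{Traces without periods}

\begin{proposition}\label{prop:periods}
Let \(\alpha\) be a \(V\)-algebra automorphism of \(B\) that induces the identity on \(B/\pi B\), and let \(T\) be a trace with \(T\circ\alpha=\zeta T\). Then
\[
\delta\colon B^\times\to E,\qquad \delta(v)\defeq\pi^{-1}\,T\log\bigl(\alpha(v)v^{-1}\bigr)
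\]
is a homomorphism, and \(\Det_T(\gamma)=\delta(\gamma(1))-\delta(\gamma(0))\) for every dagger path \(\gamma\). In particular,
\begin{equation}\label{eq:delta-log}
\delta(1+x)=T\log(1+x)\qquad\text{if \(x^m\in\pi B\) for some \(m\geq1\).}
\end{equation}
\end{proposition}

\begin{proof}
The element \(\alpha(v)v^{-1}\) lies in \(1+\pi B\), so \(\delta\) is defined. It is a homomorphism by Lemma \ref{lem:congruence} and the identity
\[
\alpha(vw)(vw)^{-1}=\bigl(\alpha(v)v^{-1}\bigr)\cdot v\bigl(\alpha(w)w^{-1}\bigr)v^{-1}.
\]
If \(\gamma\) is a dagger path, then \(\alpha(\gamma)\gamma^{-1}\) is a dagger path congruent to \(1\) mod \(\pi\). Its determinant is \((\zeta-1)\Det_T(\gamma)=\pi\Det_T(\gamma)\). By Lemma \ref{lem:congruence}, it is also \(\pi\delta(\gamma(1))-\pi\delta(\gamma(0))\). Equation \eqref{eq:delta-log} now follows from Example \ref{ex:linear}.
\end{proof}

\section{Definition of the logarithm for arbitrary groups}\label{sec:logarithm}

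Let \(A\) be the \(p\)-adic completion of \(\Z_pG\). Let \(E\) be the Banach space of sums \(\sum c_{[g]}[g]\) over \(G_\natural\) whose coefficients lie in \(F\) and tend to zero. We have a bounded trace \(\tr\colon\mathbb M_n(A)\to E\), \(a\mapsto\sum_i[a_{ii}]\), and a bounded operator \(\Phi\colon E\to E\), \([g]\mapsto[g^p]\). This section proves the following.

\begin{theorem}\label{thm:log}
There is a homomorphism \(\Gamma\colon K_1(A)\to E\) such that \(\Gamma(g)=0\) for all \(g\in G\), and
\begin{equation}\label{eq:OT}
\Gamma(u)=\Bigl(1-\frac{\Phi}{p}\Bigr)\tr\log u\qquad\text{for all }u\in1+p\,\mathbb M_n(A).
\end{equation}
\end{theorem}

\subsection{Cyclic tensor powers}

Fix \(n\geq1\). Let \(D\) be the completed \(p\)-th tensor power of \(\mathbb M_n(A)\) over \(\Z_p\). Define an automorphism \(\sigma\) of \(D\) and a bounded linear map \(\tau\colon D\to E\) by
\[
\sigma(a_1\otimes\dots\otimes a_p)=a_2\otimes\dots\otimes a_p\otimes a_1,\qquad
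\tau(a_1\otimes\dots\otimes a_p)=\tr(a_1\cdots a_p).
\]
On elementary tensors, the trace property of \(\tr\) gives
\begin{equation}\label{eq:twisted}
\tau\circ\sigma=\tau,\qquad\tau(xy)=\tau(y\,\sigma(x)).
\end{equation}
In particular, \(\tau\) restricts to a trace on the fixed point algebra \(D^\sigma\).

Consider the Banach \(V\)-algebra
\[
B\defeq V\otimes_{\Z_p}(D\rtimes_\sigma\Z/p)=\bigoplus_{i\in\Z/p}(V\otimes D)s^i,\qquad sds^{-1}=\sigma(d),\quad s^p=1.
\]
Put \(\alpha(ds^i)\defeq\zeta^ids^i\) and \(T(\sum_i d_is^i)\defeq\tau(d_1)\). For \(i+j\equiv1\) mod \(p\), Equation \eqref{eq:twisted} gives
\[
T(xs^i\,ys^j)=\tau(x\,\sigma^i(y))=\tau(\sigma^i(y)\sigma(x))=\tau(y\,\sigma^j(x))=T(ys^j\,xs^i).
\]
For other \(i,j\), both sides vanish. So \(T\) is a trace. Moreover, \(\alpha\) is an automorphism congruent to the identity mod \(\pi\), and \(T\circ\alpha=\zeta T\). Proposition \ref{prop:periods} therefore provides a homomorphism \(\delta\colon B^\times\to E\).

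We next transport \(\delta\) to \(D^\sigma\). Put \(\Nm\defeq\sum_{i\in\Z/p}\sigma^i\colon D\to D^\sigma\) and \(\nu\defeq\sum_{i\in\Z/p}s^i\in B\). The map \(\Nm\) is a \(D^\sigma\)-bimodule map, so \(I\defeq\Nm(D)\) is an ideal of \(D^\sigma\). It contains \(pD^\sigma\). For \(y,z\in D\) we have
\begin{equation}\label{eq:nu}
(y\nu)(z\nu)=y\,\Nm(z)\,\nu,\qquad T(y\nu)=\tau(y)=p^{-1}\tau(\Nm(y)).
\end{equation}
Let \(U\) be the group of units of \(D^\sigma\) that are congruent to \(1\) mod \(I\).

\begin{lemma}\label{lem:descent}
The formula \(\bar\delta(1+\Nm(y))\defeq\delta(1+y\nu)\) defines a homomorphism \(\bar\delta\colon U\to E\), which is invariant under conjugation by the units of \(D^\sigma\). For \(w\in1+pD^\sigma\), we have \(\bar\delta(w)=p^{-1}\tau\log w\).
\end{lemma}

\begin{proof}
Let \(\tilde U\) be the set of elements \(1+y\nu\) with \(y\in D\) and \(w\defeq1+\Nm(y)\in U\). Note that \(y\nu\) determines \(y\). By \eqref{eq:nu}, such an element has the inverse \(1-yw^{-1}\nu\), and
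\[
(1+y\nu)(1+z\nu)=1+\bigl(y+z+y\Nm(z)\bigr)\nu.
\]
Hence \(\tilde U\) is a subgroup of \(B^\times\), and \(1+y\nu\mapsto1+\Nm(y)\) is a surjective homomorphism \(\tilde U\to U\). If \(\Nm(y)=0\), then \((y\nu)^2=0\) and \(T(y\nu)=0\) by \eqref{eq:nu}, so that \(\delta(1+y\nu)=0\) by \eqref{eq:delta-log}. Thus \(\delta\) descends to \(U\).

A unit \(c\) of \(D^\sigma\) commutes with \(\nu\). So \(c(1+y\nu)c^{-1}=1+cyc^{-1}\nu\) is a preimage of \(cwc^{-1}\). As \(\delta\) is a homomorphism on all of \(B^\times\), this proves conjugation invariance.

For \(w\in1+pD^\sigma\), take \(y=(w-1)/p\in D^\sigma\). Then \(\Nm(y)=w-1\) and \((y\nu)^j=p^{-1}(w-1)^j\nu\) for \(j\geq 1\). In particular \((y\nu)^2\in\pi B\), and \eqref{eq:delta-log} gives the last formula.
\end{proof}

\subsection{Comparison with the diagonal}

The matrices \(b=ge_{ij}\), for \(g\in G\), form an orthonormal basis of \(\mathbb M_n(A)\). The product of two of them is either zero or again such a matrix. So
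\[
\Delta\colon\mathbb M_n(A)\to D^\sigma,\qquad\sum_b\lambda_bb\mapsto\sum_b\lambda_b\,b^{\otimes p}
\]
is a homomorphism of \(\Z_p\)-algebras, which is not unital for \(n>1\). Since \(\tr(b^p)=\Phi\tr(b)\), we have \(\tau\circ\Delta=\Phi\circ\tr\). The next congruence is the algebraic Tate diagonal. It also underlies the cyclotomic structure of group rings (\cite{BHM}) and Kaledin's noncommutative Cartier map (\cite{Kal}).

\begin{lemma}\label{lem:tate}
For all \(a\in\mathbb M_n(A)\), we have \(a^{\otimes p}-\Delta(a)\in I\).
\end{lemma}

\begin{proof}
Write \(a=\sum\lambda_bb\) and expand \(a^{\otimes p}\). The nonconstant words \(b_1\otimes\dots\otimes b_p\) fall into free \(\sigma\)-orbits, so their total contribution is \(\Nm\) of a convergent sum over orbit representatives. What remains of \(a^{\otimes p}-\Delta(a)\) is \(\sum_b(\lambda_b^p-\lambda_b)b^{\otimes p}\in pD^\sigma\subseteq I\).
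\end{proof}

The maps \(u\mapsto u^{\otimes p}\) and \(u\mapsto\Delta^+(u)\defeq1+\Delta(u-1)\) are homomorphisms from \(\GL_n(A)\) to \((D^\sigma)^\times\). They agree mod \(I\), by Lemma \ref{lem:tate} applied to \(u\) and to \(1\). So we may define
\[
w(u)\defeq u^{\otimes p}\,\Delta^+(u)^{-1}\in U,\qquad\Gamma_n(u)\defeq\bar\delta(w(u)).
\]

\begin{lemma}\label{lem:gamma-n}
The map \(\Gamma_n\colon\GL_n(A)\to E\) is a homomorphism and satisfies \eqref{eq:OT}.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:descent} and the identity
\[
w(uv)=u^{\otimes p}\,w(v)\,(u^{\otimes p})^{-1}\cdot w(u).
\]
If \(u\equiv1\) mod \(p\), then \(u^{\otimes p}\) and \(\Delta^+(u)\) lie in \(1+pD^\sigma\). Lemma \ref{lem:descent}, together with Lemma \ref{lem:congruence} for the trace \(\tau\) on \(V\otimes D^\sigma\), gives
\[
p\,\Gamma_n(u)=\tau\log(u^{\otimes p})-\tau\log\Delta^+(u).
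\]
Now \(u^{\otimes p}\) is the product of the \(p\) commuting elements \(1\otimes\dots\otimes u\otimes\dots\otimes1\), so the first term is \(p\tr\log u\). The second term is \(\tau\Delta(\log u)=\Phi\tr\log u\).
\end{proof}

\subsection{Stability}

\begin{lemma}\label{lem:stable}
For \(u\in\GL_n(A)\), we have \(\Gamma_{n+1}(u\oplus1)=\Gamma_n(u)\).
\end{lemma}

\begin{proof}
We work in the algebras attached to \(n+1\). Let \(e=1_n\oplus0\) and \(f=1-e\). A word \(J\) of length \(p\) in \(e\) and \(f\) defines an idempotent \(e_J\in D\). These idempotents are orthogonal with sum \(1\), are permuted by \(\sigma\), and commute with \(w\defeq w(u\oplus1)\). Since \((w-1)f^{\otimes p}=0\), we get a factorisation in \(U\),
\[
w=\bigl(1+(w-1)e^{\otimes p}\bigr)\prod_J\bigl(1+\Nm(y_J)\bigr),\qquad y_J\defeq(w-1)e_J,
\]
where \(J\) runs through representatives of the orbits of nonconstant words.

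The first factor is \(1+\iota(w(u)-1)\), where \(\iota\) is the corner embedding of the crossed product attached to \(n\). As \(\iota\) is compatible with \(\alpha\) and \(T\), the value of \(\bar\delta\) on this factor is \(\Gamma_n(u)\).

For nonconstant \(J\), we have \(e_Js^ie_J=0\) for \(i\ne0\). The element \(1+y_J\) is a unit of \(D\), and
\[
1+y_J\nu=(1+y_J)(1+x),\qquad x\defeq(1+y_J)^{-1}y_J(\nu-1)\in e_JB(1-e_J).
\]
We have \(\delta(1+y_J)=0\) because \(\alpha\) fixes \(D\). We have \(\delta(1+x)=0\) by \eqref{eq:delta-log}, because \(x^2=0\) and \(T(x)=0\). So the remaining factors do not contribute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
By Lemmas \ref{lem:gamma-n} and \ref{lem:stable}, the maps \(\Gamma_n\) combine to a homomorphism \(\GL(A)\to E\) satisfying \eqref{eq:OT}. It factors through the abelianisation \(K_1(A)\). For \(n=1\) and \(g\in G\), we have \(\Delta^+(g)=g^{\otimes p}\), so that \(\Gamma(g)=0\).
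\end{proof}

\begin{remark}
If \(G\) has no element of order \(p\), then \(\Phi\) preserves the coefficient of \([1]\). So the coefficient of \([1]\) in \(\frac{p}{p-1}\Gamma\) extends that of \(\tr\log\) from the congruence subgroup to \(K_1(A)\). This gives a determinant of the kind considered in \cite{Den}, with no hypothesis on \(K_1(\mathbb F_pG)\).
\end{remark}

\section{Whitehead groups}\label{sec:whitehead}

For a commutative ring \(R\), let \(\overline K_1(RG)\) be the quotient of \(K_1(RG)\) by the classes of the elements of \(G\). Then \(\overline K_1(\Z G)_\Q=\Wh(G)_\Q\), and \(\overline K_1(RH)_\Q=K_1(RH)_\Q\) for finite \(H\).

\begin{proposition}\label{prop:key}
Let \(k\) be a field of characteristic zero, and let \(x_i\in K_1(kC_i)_\Q\) be a reduced family whose sum vanishes in \(\overline K_1(kG)_\Q\). Then all the \(x_i\) are zero.
\end{proposition}

\begin{proof}
The ring \(kC_i\) is a product of fields. So \(K_1(kC_i)=(kC_i)^\times\), and restriction to a subgroup is the norm. After multiplying the family by a positive integer, we may assume that each \(x_i\) is the class of a unit \(u_i\). The hypotheses are then finitely many equations that hold up to torsion. Raising all the \(u_i\) to a common power, we may assume the following:
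\begin{enumerate}
\item \(u_i\) is \(W_GC_i\)-invariant;
\item the norm of \(u_i\) in \(kC'\) is \(1\) for every proper subgroup \(C'\subset C_i\);
\item for some \(g\in G\), the units \(\prod_iu_i\) and \(g\) have the same class in \(K_1(kG)\).
\end{enumerate}

Since \(K_1\) commutes with filtered colimits, there is a finitely generated subring \(S\subseteq k\) such that \(u_i\in(SC_i)^\times\) and (3) holds in \(K_1(SG)\). By Cassels' embedding theorem (\cite{Cas}), a finitely generated field of characteristic zero embeds into \(\Q_p\) for infinitely many \(p\), in such a way that finitely many prescribed nonzero elements become \(p\)-adic units. So we may choose a prime \(p\) and an embedding \(S\subseteq\Z_p\). The rings \((\Z/p^2)C_i\) are finite. After passing to a further common power, we therefore have \(u_i\in1+p^2\Z_pC_i\).

Put \(\ell_i\defeq\log u_i\in\Q_pC_i\) and \(\ell\defeq\sum_i[\ell_i]\). By (1), \(\ell_i\) is \(W_GC_i\)-invariant. By (2), it is primitive, because the logarithm takes norms to traces. Applying Theorem \ref{thm:log} to (3) gives
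\[
\Phi\ell=p\,\ell.
\]
Now \(\ell\) is a finite linear combination of classes of elements of finite order. Hence \(\Phi^a\ell=\Phi^b\ell\) for some \(a>b\geq0\). This reads \(p^a\ell=p^b\ell\), so \(\ell=0\). By Lemma \ref{lem:detect}, every \(\ell_i\) vanishes. The logarithm is injective on \(1+p^2\Z_pC_i\), so \(u_i=1\) for all \(i\).
\end{proof}

\begin{theorem}\label{thm:main}
Let \(R\) be a field of characteristic zero or the ring of integers of a number field. For every group \(G\), the map
\[
\colim_HK_1(RH)_\Q\longrightarrow\overline K_1(RG)_\Q
\]
is injective. In particular, the map \eqref{eq:main} is injective.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:reduced}, an element of the kernel is the sum of a reduced family \((x_i)\). Let \(k\) be the fraction field of \(R\). The images of the \(x_i\) in \(K_1(kC_i)_\Q\) form a reduced family, so they vanish by Proposition \ref{prop:key}. For a ring of integers \(R\), the kernel \(SK_1(RC_i)\) of \(K_1(RC_i)\to K_1(kC_i)\) is finite (see \cite[Chapter 2]{Ol}). Hence \(x_i=0\) for all \(i\).
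\end{proof}

For finite groups, the following inequality is an equality and amounts to Bass' rank formula.

\begin{corollary}\label{cor:rank}
For every group \(G\),
\[
\dim_\Q\Wh(G)_\Q\ \ge\ \sum_{(C)}\bigl([\Aut(C):\pm W_GC]-1\bigr),
\]
where \((C)\) runs through the conjugacy classes of finite cyclic subgroups, and \(\pm W_GC\) is generated by \(W_GC\) and inversion.
\end{corollary}

\begin{proof}
By the proof of Theorem \ref{thm:main}, the direct sum over \((C)\) of the spaces of primitive, \(W_GC\)-invariant elements of \(K_1(\Z C)_\Q=(\Z C)^\times\otimes\Q\) embeds into \(\Wh(G)_\Q\). For a unit \(u\) of \(\Z C\), define \(L(u)\in\R C\) by \(\chi(L(u))=\log|\chi(u)|\) for all complex characters \(\chi\) of \(C\). By Dirichlet's unit theorem, \(L\) identifies \((\Z C)^\times\otimes\R\) with the space of inversion-invariant elements of \(\R C\) whose average over \(\Aut(C)\) is zero. The map \(L\) is equivariant and takes norms to traces. So the primitive, \(W_GC\)-invariant elements correspond to the \(\pm W_GC\)-invariant functions on the generators of \(C\) with sum zero. This space has the stated dimension.
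\end{proof}

\begin{example}
Let \(q\ge5\) be a prime, and let \(G\) be a nontrivial group in which every element has order a power of \(q\). For a subgroup \(C\) of order \(q\), the group \(W_GC\) is a \(q\)-group of order dividing \(q-1\), and so is trivial. Hence \(\Wh(G)\) has rank at least \((q-3)/2\).

If \(G\) is a group of orientation-preserving homeomorphisms of the circle, the rotation number shows that every \(W_GC\) is trivial. So \(\Wh(G)\) has infinite rank whenever \(G\) has torsion elements of unbounded order. For Thompson's group \(T\), this was deduced by Geoghegan and Varisco (\cite{GV}) from \cite{LRRV} and the finiteness properties of its centralisers.
\end{example}

\section{Assembly maps in low degrees}\label{sec:assembly}

\subsection{Degree one over a field}

The Hattori--Stallings rank \(r\colon K_0(RG)\to R[G_\natural]\) sends an idempotent matrix \(e\) to \(\tr(e)\). For a finite cyclic group \(C\) and a field \(k\) of characteristic zero, \(r\colon K_0(kC)_\Q\to kC\) is injective, because the minimal idempotents of \(kC\) are linearly independent. It takes restrictions to traces, and so it preserves primitive elements.

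\begin{theorem}\label{thm:field}
For every group \(G\) and every field \(k\) of characteristic zero, the assembly map \(H_1^G(\underline EG;\mathbf K_k)_\Q\to K_1(kG)_\Q\) is injective.
\end{theorem}

\begin{proof}
The rings \(kC\) have no negative \(K\)-theory. So by \eqref{eq:chern}, an element of the kernel has the form \(z_0+z_1\), where \(z_a\) lies in the summands with indices \((a,1-a)\). Its Dennis trace over \(k\) vanishes, since the assembly map in Hochschild homology is injective. The Dennis trace respects the decomposition \eqref{eq:chern}. As in \cite{LR}, it is injective on the summands with indices \((1,0)\), because \(r\) is injective on \(K_0(kC)_\Q\) and \(W_GC\) is finite. Therefore \(z_1=0\). Theorem \ref{thm:main} now gives \(z_0=0\).
\end{proof}

\subsection{Negative degrees over the integers}

The injectivity results of \cite{LRRV} concern connective \(K\)-theory, and so do not see the groups \(K_{-1}(\Z C)\). To detect these we need the degree zero counterpart of the equation \(\Phi\ell=p\ell\). It is classical (see \cite{Bass76,Lin}), and we include the short proof. As the prime will vary, we write \(\Phi_j[g]=[g^j]\) for \(j\in\Z\).

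\begin{lemma}\label{lem:rank}
For \(x\in K_0(\Z_pG)_\Q\), we have \(\Phi_p\,r(x)=r(x)\). Consequently, \(r(x)\) vanishes on the classes of elements whose order is finite and divisible by \(p\).
\end{lemma}

\begin{proof}
Let \(a\) be a matrix over \(\Z_pG\). Expand \(\tr(a^{p^m})\) as a sum over words of length \(p^m\) in the basis elements \(ge_{ij}\), and collect the words into rotation orbits. Let \(v\) be a word of length \(p^{m-l}\) that is not a proper power, and let \(\lambda\) be its coefficient. The orbit of \(v^{p^l}\) contributes \(p^{m-l}\lambda^{p^l}\tr(v^{p^l})\). For \(l=0\), this is divisible by \(p^m\). For \(l\ge1\), we have \(\lambda^{p^l}\equiv\lambda^{p^{l-1}}\) mod \(p^l\) and \(\tr(v^{p^l})=\Phi_p\tr(v^{p^{l-1}})\). Hence
\[
\tr(a^{p^m})\equiv\Phi_p\tr(a^{p^{m-1}})\pmod{p^m}.
\]
For idempotent \(a\), letting \(m\to\infty\) proves the first claim.

It follows that the finite support of \(r(x)\) is contained in its image under \(\Phi_p\), so that \(\Phi_p\) permutes it. Each \(g\) with \([g]\) in the support is therefore conjugate to \(g^{p^m}\) for some \(m\ge1\). If \(g\) has finite order, that order is prime to \(p\).
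\end{proof}

Let \(\widehat\Z=\prod_p\Z_p\) and \(\widehat\Q=\widehat\Z\otimes\Q\). The arithmetic square gives an exact sequence
\begin{equation}\label{eq:MV}
K_0(\Q G)\oplus K_0(\widehat\Z G)\longrightarrow K_0(\widehat\Q G)\overset{\partial}\longrightarrow K_{-1}(\Z G),
\end{equation}
natural in \(G\) (see \cite[Section V.7]{Wei}). Since \(\Q_p\) is a direct factor of \(\widehat\Q\), the boundary map restricts to maps \(\partial_p\colon K_0(\Q_pG)\to K_{-1}(\Z G)\). For finite \(H\), the results of Carter (\cite{Car}) say that \(K_n(\Z H)=0\) for \(n\le-2\), and that
\begin{equation}\label{eq:carter}
K_0(\Q H)\longrightarrow\bigoplus_pK_0(\Q_pH)/K_0(\Z_pH)\xrightarrow{\ \sum\partial_p\ }K_{-1}(\Z H)\longrightarrow0
\end{equation}
is exact. The summand at \(p\) vanishes unless \(p\) divides \(|H|\).

\begin{theorem}\label{thm:negative}
For every group \(G\) and every \(n<0\), the assembly map \(H_n^G(\underline EG;\mathbf K_\Z)_\Q\to K_n(\Z G)_\Q\) is injective.
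\end{theorem}

\begin{proof}
By \eqref{eq:chern} and Carter's vanishing theorem, the source is zero for \(n\le-2\), and it is \(\colim_HK_{-1}(\Z H)_\Q\) for \(n=-1\). Let \(\xi\) lie in the kernel. By \eqref{eq:carter}, we can write \(\xi=\sum_p\partial_py_p\) with \(y_p\in\colim_HK_0(\Q_pH)_\Q\), almost all zero. By \eqref{eq:MV}, followed by projection to each factor \(\Q_p\), there are \(a\in K_0(\Q G)_\Q\) and \(b_p\in K_0(\Z_pG)_\Q\) with
\[
y_p=a+b_p\quad\text{in }K_0(\Q_pG)_\Q\text{ for every prime }p.
\]

Let \(r_0\) be the part of \(r(a)\in\Q[G_\natural]\) supported on elements of finite order, and let \(m\) be a common multiple of the orders that occur. The class \(a\) is defined over \(\Z_q\) for almost all primes \(q\). For these, Lemma \ref{lem:rank} gives \(\Phi_qr_0=r_0\). By Dirichlet's theorem on primes in arithmetic progressions, \(\Phi_jr_0=r_0\) for all \(j\in(\Z/m)^\times\). Averaging over \(j\) writes \(r_0\) as a rational combination of the sums \(\sum_{\langle g\rangle=C}[g]\) for finite cyclic \(C\). By M\"obius inversion, \(r_0\) is then a rational combination of the ranks of the idempotents \(|C|^{-1}\sum_{g\in C}g\). Thus \(r_0=r(a')\) for some \(a'\in\colim_HK_0(\Q H)_\Q\).

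Fix \(p\). The element \(r(y_p-a')\) is the part of \(r(b_p)\) supported on elements of finite order. By Lemma \ref{lem:rank}, it vanishes on elements of order divisible by \(p\). Write \(y_p-a'\) as the sum of a reduced family \(x_i\in K_0(\Q_pC_i)_\Q\). Lemma \ref{lem:detect} shows that \(r(x_i)=0\), and hence \(x_i=0\), whenever \(p\) divides \(|C_i|\). The remaining \(x_i\) come from \(K_0(\Z_pC_i)_\Q\).

So \((y_p)_p\) and \(a'\) have the same image in the rationalised colimit of the middle terms of \eqref{eq:carter}. Therefore \(\xi=0\).
\end{proof}

\begin{remark}
We do not prove rational injectivity of the assembly map in all degrees. Our arguments leave out the summands of \eqref{eq:chern} with \(b\geq2\), and those with \(a>0\) and \(b\neq0\). The reason that no finiteness hypothesis is needed for \(a=0\) is that \(\Z[G_\natural]\) is a free abelian group, and so embeds into its \(p\)-adic completion. For \(a>0\), the group \(H_a(Z_GC;\Z)\) can contain divisible classes, which completion kills.
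\end{remark}

\end{document}
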